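\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\tilt}{\mathsf{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\la}{\langle}
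\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Algebraic groups, tensor ideals, commuting nilpotent elements]{Algebraic groups, tensor ideals, and commuting nilpotent elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the thick tensor ideals in the bounded derived category of finite-dimensional representations of any affine algebraic group over an algebraically closed field of characteristic $p>0$, and more generally in the category of equivariant perfect complexes on a quasi-projective scheme. The answer is given by a space of one-parameter subgroups in which the parameter has $p$-power roots of unbounded order. For $\GL_n$ in any characteristic, and for a reductive group when $p$ exceeds the Coxeter number, this space consists of the infinite sequences of commuting $p$-nilpotent elements of the Lie algebra. As an application, for these groups the weight cells of tilting modules are detected by the support varieties of the Frobenius kernels.
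\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main objects}\label{ss:main}

Let $G$ be a connected reductive group over an algebraically closed field $\bk$ of characteristic $p>0$, with simply connected derived subgroup and Coxeter number $h$. Let $\Rep(G)$ be the category of finite-dimensional $G$-modules. When $p>h$, Achar and Riche~\cite{AR} describe the derived categories of blocks of $\Rep(G)$ through equivariant coherent sheaves on Springer resolutions. Besides character formulas, their theorem was aimed at support varieties, and it led to the results of~\cite{AHR1,AH} on that subject. It treats one block at a time, and it records tensor products only with Frobenius twists.

This paper determines the geometry attached to the whole of $\Db\Rep(G)$, with its tensor product. For an object $N$, let $\la N\ra$ be the \emph{thick tensor ideal} it generates: the objects obtained from $N$ by shifts, cones, direct summands, and tensor products with arbitrary objects. The problem is to decide when $M\in\la N\ra$, and to list all thick tensor ideals. Equivalently, one asks for the spectrum of $\Db\Rep(G)$ in the sense of Balmer~\cite{Ba1}.

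For quantum groups at a root of unity such questions are governed by the nilpotent cone; see~\cite{Os,Bez,BKN,Co}. For $G$, the nilpotent cone accounts only for the first Frobenius kernel $G_1$. We will see that infinitely many copies of it are needed.

Fix an algebraically closed extension $K$ of $\bk$ of uncountable transcendence degree. Suppose that $G=\GL_n$ or that $p>h$, and set
\begin{equation}\label{eqn:V-intro}
\V(G)=\{(e_0,e_1,e_2,\dots)\mid e_j\in \mathrm{Lie}(G_K),\ e_j^{[p]}=0,\ [e_i,e_j]=0\}.
\end{equation}
The group $G(K)$ acts by conjugation, and $c\in K^\times$ acts by $e_j\mapsto c^{1/p^j}e_j$. A point of $\V(G)$ defines an operator $\Theta$ on each $G$-module, namely the coefficient of $t$ in the action of
\[
\exp(e_0t)\,\exp(e_1t^{1/p})\,\exp(e_2t^{1/p^2})\cdots .
\]
This coefficient is a finite sum, and $\Theta^p=0$. The \emph{support} $\supp(M)$ of $M\in\Db\Rep(G)$ is the set of points at which $M_K$ is not a perfect complex over $K[\Theta]/(\Theta^p)$. A subset of $\V(G)$ is \emph{admissible} if it is stable under $G(K)\times K^\times$ and is defined by finitely many polynomial equations over $\bk$.

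\begin{thm}\label{thm:reductive}
Assume that $G=\GL_n$ or that $p>h$.
\begin{enumerate}
\item The map $\cI\mapsto\bigcup_{M\in\cI}\supp(M)$ is a bijection from the thick tensor ideals of $\Db\Rep(G)$ to the unions of admissible subsets of $\V(G)$.
\item For $G$-modules $M$ and $N$, we have $M\in\la N\ra$ if and only if their support varieties over the Frobenius kernels satisfy $V_{G_r}(M)\subset V_{G_r}(N)$ for all $r\ge1$.
\end{enumerate}
\end{thm}

These ideals come in continuous families. For $\GL_2$, every point has the form $(a_0e,a_1e,\dots)$ with $e$ nilpotent, and the equations $a_0a_2^p=c\,a_1^{p+1}$, for $c\in\bk$, define pairwise distinct ideals.

\subsection{Statements and strategy}

The proof passes through subgroups that are neither reduced nor connected, and it gives a much more general result. By an \emph{algebraic group} we mean an affine group scheme of finite type. By a \emph{$G$-scheme} we mean a $G$-stable locally closed subscheme of the projective space of a finite-dimensional $G$-module. We write $\Perf^G(X)$ for the category of $G$-equivariant perfect complexes on $X$. It equals $\Db\Coh^G(X)$ if $X$ is smooth, and $\Db\Rep(G)$ if $X$ is a point.

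Let $G$ be any algebraic group over $\bk$, and let $X$ be a $G$-scheme. There is no restriction on $p$. In Section~\ref{sec:V} we define a set $\V(G)$ of \emph{generalized one-parameter subgroups}, which agrees with~\eqref{eqn:V-intro} in the cases above. Supports and admissible subsets make sense in
\[
\V(X/G)=\{(x,\gamma)\mid x\in X(K),\ \gamma\in\V(G_x)\},
\]
where $G_x$ is the scheme-theoretic stabilizer.

\begin{thm}[Detection theorem]\label{thm:detection}
For $M,N\in\Perf^G(X)$, we have $M\in\la N\ra$ if and only if $\supp(M)\subset\supp(N)$.
\end{thm}

\begin{thm}[Realization theorem]\label{thm:realization}
The supports of the objects of $\Perf^G(X)$ are exactly the admissible subsets of $\V(X/G)$.
\end{thm}

Together they give our main result.

\begin{thm}[Classification theorem]\label{thm:classification}
Taking supports is a bijection from the thick tensor ideals of $\Perf^G(X)$ to the unions of admissible subsets of $\V(X/G)$. The prime ideals are the ideals
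\[
\cP_v=\{M\mid v\notin\supp(M)\},\qquad v\in\V(X/G),
\]
and $\cP_v=\cP_{v'}$ if and only if the $G(K)\times K^\times$-orbits of $v$ and $v'$ have the same closure in the $\bk$-Zariski topology.
\end{thm}

Thus the Balmer spectrum of $\Perf^G(X)$ is the maximal $T_0$ quotient of $\V(X/G)$, for the topology whose closed sets are the invariant $\bk$-closed sets.

\subsection{Elementary subgroups and the detection theorem}

Call an algebraic group \emph{elementary} if it embeds in some $\Ga^d$. We deduce Theorem~\ref{thm:detection} from a nilpotence theorem (Theorem~\ref{thm:nilpotence}): a morphism out of the unit object is tensor-nilpotent as soon as it is so on every elementary subgroup of every stabilizer.

After a reduction to unipotent groups, the argument follows the plan of Quillen and Venkov~\cite{QV}, with Steenrod operations used as in Serre's theorem on Bocksteins~\cite{Se1}. That plan was adapted to finite group schemes in~\cite{SFB2,Be,Su}. In positive dimension the cohomology ring is not noetherian, and the regular representation of $\Ga$ is infinite-dimensional. We deal with the first difficulty by a countability argument, and with the second by a degree estimate (Lemma~\ref{lem:QV}).

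\subsection{Steinberg modules and the realization theorem}

For a finite group scheme, closed sets are realized by cones of cohomology classes. For a reductive group this is impossible, since $H^{>0}(G,\bk)=0$. We start instead from the Steinberg module $\St_r$ of $\GL_n$, and show that its support is defined by $e_0=\dots=e_{r-1}=0$. The universal $p$-nilpotent operator of Friedlander and Pevtsova~\cite{FP2} turns $\St_r$ into a vector bundle on the scheme of nonzero commuting $p$-nilpotent $r$-tuples. The support of its fibre at $\mu$ lies over the orbit of $\mu$ under rescaling. An arbitrary admissible set is then realized by the cohomology of the endomorphism bundle over a closed subscheme.

\subsection{Relationship with earlier classifications}

For $G=1$, Theorem~\ref{thm:classification} is a case of Thomason's theorem~\cite{Th}. For $X$ a point and $G$ finite it is due to Benson--Carlson--Rickard~\cite{BCR} for constant groups, and to Friedlander--Pevtsova and Benson--Iyengar--Krause--Pevtsova~\cite{FP1,BIKP} for group schemes. Hall~\cite{Ha} treats tame stacks, and Lau~\cite{La} certain Deligne--Mumford stacks. Of these classifications we use only the case of truncated polynomial algebras.

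Our definition of support extends the description of $V_{G_r}(M)$ by Suslin, Friedlander and Bendel~\cite{SFB1,SFB2}. Friedlander~\cite{F1,F2} has developed support theories for algebraic groups from one-parameter subgroups and Frobenius kernels, with operators closely related to $\Theta$. We are not aware of an earlier classification of the thick tensor ideals of $\Db\Rep(G)$ for general reductive groups in characteristic $p$.

\subsection{Application: weight cells}

Following Ostrik~\cite{Os}, two dominant weights lie in the same \emph{weight cell} if the corresponding indecomposable tilting modules generate the same tensor ideal of tilting modules. For quantum groups, this happens exactly when the two modules have the same support variety. The analogous statement for $G_1$ is false, and Achar, Hardesty and Riche ask in~\cite[\S4.2]{AHR2} how weight cells are related to support varieties in the reductive case. We show that the quantum statement holds for reductive groups in every characteristic, once supports are taken in $\V(G)$ (Corollary~\ref{cor:cells}). We do not compute the supports of individual tilting modules.

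\subsection{Contents}

Part~\ref{pt:prelim} sets up the support theory. Part~\ref{pt:detection} proves the detection theorem. Part~\ref{pt:realization} proves the realization and classification theorems, and specializes them to reductive groups.

\part{Preliminary results}\label{pt:prelim}

\textbf{Overview.} Section~\ref{sec:V} contains the definitions. In Section~\ref{sec:elementary} we identify supports for elementary groups with rank varieties. Section~\ref{sec:orbits} gives a method for passing from a scheme to a single orbit, which is used in both of the later parts.

\section{Generalized one-parameter subgroups}\label{sec:V}

\subsection{A ring of series}

For $a\in\mathbb Z[1/p]$ with $0\le a<p$, write $a=\sum_{j\ge0}a_jp^{-j}$ for the finite expansion in base $p$, and put $|a|=\sum a_j$. Let $R$ be the space of formal sums $\sum_a c_at^a$, with $c_a\in K$, such that $|a|$ is bounded on the set where $c_a\ne0$. We note that
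\begin{equation}\label{eqn:finite}
\text{a given number is a sum of at most $d$ powers of $p$ in only finitely many ways.}
\end{equation}
Indeed, in such an expression for $a$ the largest term lies between $a/d$ and $a$, and one uses induction on $d$. Since also $|a+b|\le|a|+|b|$, the rule $t^at^b=t^{a+b}$, with $t^a=0$ for $a\ge p$, makes $R$ a commutative $K$-algebra.

Let $R_2$ be the analogous algebra in two variables $t,s$. There is a homomorphism $R\to R_2$, written $f(t)\mapsto f(t+s)$, which replaces $t^a$ by $\prod_j(t^{1/p^j}+s^{1/p^j})^{a_j}$. The series satisfying $f(t+s)=f(t)+f(s)$ are those of the form $\sum_{j\ge0}c_jt^{1/p^j}$. We call them \emph{additive}.

\begin{defn}
For an algebraic group $G$ over $\bk$ or $K$, we set
\[
\V(G)=\{\gamma\in G(R)\mid \gamma(t+s)=\gamma(t)\gamma(s)\text{ in }G(R_2)\}.
\]
\end{defn}

This set is functorial in $G$. The group $G(K)$ acts on it by conjugation, and $c\in K$ acts by $(c\cdot\gamma)(t)=\gamma(ct)$.

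\begin{lem}\label{lem:GLn}
For $\gamma\in\V(\GL_n)$, let $e_j$ be the coefficient of $t^{1/p^j}$ in $\gamma$. The map $\gamma\mapsto(e_j)_{j\ge0}$ is a bijection onto the set of sequences of commuting matrices with $e_j^p=0$.
\end{lem}

\begin{proof}
Write $\gamma=\sum\gamma_at^a$. The defining condition says that $\gamma_0=1$, that $\gamma_a\gamma_b=\prod_j\binom{a_j+b_j}{a_j}\gamma_{a+b}$ if $a_j+b_j<p$ for all $j$, and that $\gamma_a\gamma_b=0$ otherwise. So the $e_j$ commute, $e_j^p=0$, and $\gamma_a=\prod_je_j^{a_j}/a_j!$. Conversely these formulas define an element of $\V(\GL_n)$, because a product of $n$ commuting nilpotent matrices vanishes.
\end{proof}

We call the $e_j$ the \emph{coordinates} of $\gamma$. In particular $\V(\Gm)=\{1\}$. Since $\det\gamma=1$, it follows from~\eqref{eqn:finite} that for $f\in\cO(\GL_n)$, each coefficient of $f(\gamma)\in R$ is a polynomial in the entries of finitely many coordinates.

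\subsection{Supports}

Let $\gamma\in\V(G)$, and let $M$ be a finite-dimensional $G_K$-module. We denote by $\Theta_\gamma$ the coordinate $e_0$ of the image of $\gamma$ in $\V(\GL(M))$. This operator is natural in $M$, so it is defined on all rational modules. For a bounded complex $M$ of such modules, let $\sH_\gamma(M)$ be the total cohomology of the double complex
\[
\cdots\to M\xrightarrow{\Theta_\gamma}M\xrightarrow{\Theta_\gamma^{p-1}}M\xrightarrow{\Theta_\gamma}M\to\cdots.
\]
This is a cohomological functor. For $M\in\Db\Rep(G_K)$, it vanishes if and only if $M$ is perfect over $K[u]/(u^p)$, where $u$ acts by $\Theta_\gamma$.

Let $X$ be a $G$-scheme. For $M\in\Perf^G(X)$ and $x\in X(K)$, let $M_x\in\Db\Rep(G_x)$ be the derived fibre. We set
\[
\supp(M)=\{(x,\gamma)\in\V(X/G)\mid\sH_\gamma(M_x)\ne0\}.
\]
Supports are compatible with pullback and with restriction along group homomorphisms.

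Choose an embedding $G\subset\GL_n$. The pairs $(g,x)$ with $gx=x$ form a closed subscheme $I\subset G\times X$. Therefore $\V(X/G)$ is the set of $K$-points of a closed subscheme of $X\times\prod_{j\ge0}\gl_n$. Let
\[
\tau_r:\V(X/G)\to (X\times\gl_n^r)(K),\qquad(x,\gamma)\mapsto(x,e_0,\dots,e_{r-1}).
\]

\begin{defn}
A subset of $\V(X/G)$ is \emph{admissible} if it is stable under $G(K)\times K^\times$ and is the preimage under some $\tau_r$ of a closed $\bk$-subscheme of $X\times\gl_n^r$.
\end{defn}

This does not depend on the embedding, by the remark following Lemma~\ref{lem:GLn}.

\begin{lem}\label{lem:admissible}
For $M\in\Perf^G(X)$, the set $\supp(M)$ is admissible.
\end{lem}

\begin{proof}
Stability is clear. Represent $M$ by a bounded complex of equivariant vector bundles, and cover $X$ by finitely many affine open sets $X'$ on which these bundles are trivial. Over $X'$, the action of $I$ is given by matrices of functions that extend to $G\times X'$. So the entries of $\Theta_\gamma$ on $M_x$ are regular functions of $x$ and of finitely many coordinates. The total complex computing $\sH_\gamma(M_x)$ is $2$-periodic with finite-dimensional terms, so its failure to be exact is a closed condition on these entries.
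\end{proof}

\section{Elementary groups}\label{sec:elementary}

From here to the end of~\S\ref{ss:nilpotence}, groups and schemes are over $K$.

\subsection{Envelopes}

For $\gamma\in\V(G)$, let $E_\gamma$ be the smallest closed subgroup scheme of $G$ such that $\gamma\in E_\gamma(R)$.

\begin{lem}\label{lem:envelope}
A set of elements of $\V(\GL_n)$ whose coordinates all commute is contained in $\V(E)$ for some elementary subgroup $E$. In particular, $E_\gamma$ is always elementary.
\end{lem}

\begin{proof}
Let $\fm$ be the algebra without unit generated by the coordinates. It is commutative, and $y^p=0$ for all $y\in\fm$. The group $E=1+\fm$ is smooth, connected, commutative, unipotent and killed by $p$. Such a group is isomorphic to $\Ga^d$; see~\cite[Chap.~VII]{Se2}.
\end{proof}

\subsection{Rank varieties}\label{ss:rank}

For an algebraic group $U$, let $\A(U)=\Hom(U,\Ga)=H^1(U,K)$. This is a vector space of countable dimension. It has a semilinear operator $F$, given by the $p$-th power in $\cO(U)$.

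Let $E$ be elementary. Then $\cO(E)=\Sym(\A(E))/(f^p-Ff)$ by~\cite[IV, \S3, no.~6]{DG}. If $f_1,f_2,\dots$ is a basis of $\A(E)$, the monomials in the $f_i$ with all exponents less than $p$ form a basis of $\cO(E)$. Those which involve only $f_1,\dots,f_m$ span a subcoalgebra, whose dual algebra is
\[
\Lambda_m=K[u_1,\dots,u_m]/(u_1^p,\dots,u_m^p).
\]
Hence $\Rep(E)$ is the increasing union of the categories of finite-dimensional $\Lambda_m$-modules.

The \emph{rank variety} of a bounded complex $N$ of such modules is the set of $c\in K^m$ for which $N$ is not perfect over $K[u]/(u^p)$, where $u$ acts by $\sum c_iu_i$. We use the following standard facts; see~\cite{Ca1,Ca2,AS} for the first three and~\cite{BCR,CI} for the last.
\begin{itemize}
\item[(R1)] For $c\ne0$, one may replace $\sum c_iu_i$ by any element congruent to it modulo the square of the radical.
\item[(R2)] A module is free if and only if its rank variety is contained in $\{0\}$.
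\item[(R3)] Rank varieties are closed cones, and every closed cone occurs.
\item[(R4)] If the rank variety of $M$ is contained in that of $N$, then $M$ lies in the thick subcategory of $\Db(\Lambda_m)$ generated by $N$.
\end{itemize}

For $\gamma\in\V(E)$ and $f\in\A(E)$, let $\varphi_\gamma(f)$ be the coefficient of $t$ in $f(\gamma)$.

\begin{prop}\label{prop:elementary}
Let $E$ be elementary, and let $M,N\in\Db\Rep(E)$.
\begin{enumerate}
\item\label{it:dual} The map $\gamma\mapsto\varphi_\gamma$ is a group isomorphism $\V(E)\to\A(E)^*$, compatible with the action of scalars.
\item\label{it:rank} If $N$ is a complex of $\Lambda_m$-modules, then $\supp(N)$ is the preimage of its rank variety under $\A(E)^*\to K^m$.
\item\label{it:thick} If $\supp(M)\subset\supp(N)$, then $M\in\la N\ra$.
\item\label{it:injective} If $\gamma\ne1$, then $\sH_\gamma(\cO(E))=0$.
\end{enumerate}
\end{prop}

\begin{proof}
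By the presentation of $\cO(E)$, an element of $\V(E)$ is a linear map from $\A(E)$ to additive series which intertwines $F$ with the $p$-th power. These are exactly the maps
\[
f\mapsto\sum_{j\ge0}\varphi(F^jf)^{1/p^j}t^{1/p^j},\qquad\varphi\in\A(E)^*.
\]
This proves~\eqref{it:dual}. On $\Lambda_m$-modules, $\Theta_\gamma$ acts by an element congruent to $\sum\varphi_\gamma(f_i)u_i$ modulo the square of the radical. For $\gamma\ne1$ this linear form is nonzero once $m$ is large, and for $\gamma=1$ we have $\Theta_\gamma=0$. So~\eqref{it:rank} follows from (R1), and then~\eqref{it:thick} follows from (R4). Finally, $\cO(E)$ is the union of the free $\Lambda_m$-modules $\Lambda_m^*$, which gives~\eqref{it:injective}.
\end{proof}

\begin{cor}\label{cor:tensor}
For any $G$ and $X$, and for $M,N\in\Perf^G(X)$, we have $\supp(M\otimes N)=\supp(M)\cap\supp(N)$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:envelope} we may work in $\Db\Rep(E)$ with $E$ elementary. This category is generated by the unit object, so all its thick subcategories are ideals. Applying this to the kernel of $\sH_\gamma$, we get the inclusion $\subset$.

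By (R3) there is an object $L$ with support $\supp(M)\cap\supp(N)$. It lies in $\la M\ra\cap\la N\ra$, so $L\otimes L\in\la M\otimes N\ra$. Since $L$ is a summand of $L\otimes L^*\otimes L$, we get $L\in\la M\otimes N\ra$. This gives the other inclusion.
\end{proof}

\begin{lem}\label{lem:join}
Let $E$ be elementary, let $\mu\in\V(E)$, and let $N\in\Rep(E)$ be a nonzero module with $\mu\notin\supp(N)$. In the vector space $\V(E)$ we have
\[
\supp(N/\Theta_\mu N)=\supp(N)+K\mu.
\]
\end{lem}

\begin{proof}
Both sides contain $K\mu$, by (R1). Let $\gamma\notin K\mu$. For $m$ large, $\Theta_\mu$ and $\Theta_\gamma$ generate a subalgebra $K[u,v]/(u^p,v^p)$ of $\Lambda_m$. Since $N$ is free over $K[u]/(u^p)$, it is free over this subalgebra if and only if $N/uN$ is free over $K[v]/(v^p)$. By (R1) and (R2), the first condition says that $\supp(N)$ meets $K\mu+K\gamma$ only in $0$. As $\mu\notin\supp(N)$, this is equivalent to $\gamma\notin\supp(N)+K\mu$.
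\end{proof}

\section{Orbits and fixed points}\label{sec:orbits}

We will make repeated use of an observation that goes back to Amitsur and Dixmier.

\begin{lem}\label{lem:dixmier}
Let $y$ be an endomorphism of a nonzero $K$-vector space of countable dimension. Then $y-c$ is noninvertible for some $c\in K$.
\end{lem}

\begin{proof}
Otherwise the space is a module over the field of rational functions in one variable, which has uncountable dimension over $K$.
\end{proof}

\begin{lem}\label{lem:orbit}
Let $U$ be a unipotent algebraic group and $Y$ a quasi-affine $U$-scheme. Let $\sH$ be a $K$-linear cohomological functor from $\Db\Coh^U(Y)$ to graded vector spaces of countable dimension. If $\sH\ne0$, there are a closed orbit $U/U_y\subset Y$ and an equivariant coherent sheaf $N$ on this orbit such that $\sH(N)\ne0$.
\end{lem}

\begin{proof}
Choose a minimal $U$-stable closed subscheme $Z$ that carries an equivariant coherent sheaf $N$ with $\sH(N)\ne0$. Let $f$ be an invariant function on $Z$. By Lemma~\ref{lem:dixmier}, some $f-c$ is noninvertible on $\sH(N)$. So $\sH$ is nonzero on the kernel or the cokernel of $f-c:N\to N$. Both are sheaves on the zero scheme of $f-c$, and minimality gives $f=c$.

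A nonzero $U$-stable ideal sheaf on $Z$ has nonzero sections, since $Z$ is quasi-affine. It then has a nonzero invariant section, since $U$ is unipotent. So it is the unit ideal. An orbit of minimal dimension in $Z$ is a nonempty $U$-stable closed subscheme, and hence equals $Z$.
\end{proof}

\begin{lem}\label{lem:fixed}
Let $\gamma\in\V(G)$ and $E=E_\gamma$. Let $Y$ be a quasi-affine $E$-scheme, and $\cF$ an equivariant vector bundle on $Y$. Suppose that $\sH_\gamma(R\Gamma(Y,\cF\otimes N))\ne0$ for some $N\in\Coh^E(Y)$. Then $E$ fixes a point $y\in Y(K)$ such that $\gamma\in\supp(\cF_y)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:orbit}, we may assume that $N$ is a sheaf on an orbit $E/E_y$. This orbit is affine, and the $E_y$-module $N_y$ is filtered by trivial modules. Hence $\sH_\gamma(\Ind_{E_y}^E\cF_y)\ne0$. It remains to see that $E_y=E$. If not, the image of $\gamma$ in the elementary group $E/E_y$ is nontrivial, by minimality of $E$. The induced module is filtered by copies of $\cO(E/E_y)$, which contradicts Proposition~\ref{prop:elementary}\eqref{it:injective}.
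\end{proof}

\part{Detection theorems}\label{pt:detection}

\textbf{Overview.} In Section~\ref{sec:unipotent} we show that tensor-nilpotence for a unipotent group is detected on its elementary subgroups. In Section~\ref{sec:detection} we extend this to all groups and schemes, and deduce Theorem~\ref{thm:detection}.

\section{Nilpotence for unipotent groups}\label{sec:unipotent}

A morphism $f$ is \emph{nilpotent} if $f^{\otimes n}=0$ for some $n$. It is \emph{nilpotent on an object $L$} if $f^{\otimes n}\otimes L=0$ for some $n$. The objects on which $f$ is nilpotent form a thick tensor ideal; see~\cite{Ba2}.

\subsection{Passing to the kernel of a character}

Let $W_r\subset\cO(\Ga)=K[z]$ be the submodule of polynomials of degree less than $p^r$. Let $\zeta\in H^2(\Ga,K)$ be the class of
\[
0\to K\to W_1\xrightarrow{d/dz}W_1\to K\to0.
\]
For a unipotent group $U$ and $g\in\A(U)$, put $\zeta_g=g^*\zeta$, and let $C(g)\in\Db\Rep(U)$ be the cone of $\zeta_g:K\to K[2]$. The map $g\mapsto\zeta_g$ is additive, and $\zeta_{cg}=c^p\zeta_g$. We have
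\begin{equation}\label{eqn:cones}
C(g)\in\la g^*W_1\ra,\qquad g^*W_s\cong\bigotimes_{j<s}(F^jg)^*W_1,
\end{equation}
where the isomorphism is given by multiplication of polynomials.

\begin{lem}\label{lem:QV}
Let $g\in\A(U)$, and let $f:K\to L$ be a morphism in $\Db\Rep(U)$ whose restriction to $\ker g$ is nilpotent. Then $f$ is nilpotent on $g^*W_s$ for some $s$.
\end{lem}

\begin{proof}
Put $H=\ker g$. Replacing $f$ by a power, we may assume that $f|_H=0$. By adjunction, the composition $K\to L\to L\otimes\cO(U/H)$ vanishes. The module $\cO(\Ga)$ is injective over the subgroup $U/H\subset\Ga$, so there is a $U$-morphism $\cO(U/H)\to\cO(\Ga)$ sending $1$ to $1$. Since cohomology commutes with direct limits, $K\to L\otimes g^*W_r$ vanishes for some $r$. Therefore $f$ factors through $L\otimes g^*\xi$, where $Q=W_r/K$ and $\xi:Q[-1]\to K$ is the connecting morphism.

It now suffices to prove that $\xi^{\otimes2}\otimes W_s=0$ in $\Db\Rep(\Ga)$ for $s=r+1$. Grade all modules by polynomial degree. Our morphism is a class of degree $0$ in $\Ext^2_{\Ga}(Q^{\otimes2}\otimes W_s,W_s)$. Take the normalized cobar resolution of $K$, pull it back along $z\mapsto z^{p^s}$, and tensor it with $W_s$. Since $W_s\otimes K[z^{p^s}]\cong K[z]$, the result is an injective resolution of $W_s$, with $i$-th term
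\[
K[z]\otimes\bigl(z^{p^s}K[z^{p^s}]\bigr)^{\otimes i}.
\]
For $i=2$ this term lies in degrees at least $2p^s$. The degrees of $Q^{\otimes2}\otimes W_s$ are at most $2(p^r-1)+p^s-1<2p^s$. So the class vanishes.
\end{proof}

\subsection{Relations among the classes $\zeta_g$}

Let $E$ be elementary, with $f_1,f_2,\dots$ a basis of $\A(E)$. By~\S\ref{ss:rank}, $H^\bullet(E,K)$ is the direct limit of the algebras $\Ext^\bullet_{\Lambda_m}(K,K)$. For odd $p$ it is $\bigwedge\A(E)\otimes K[\zeta_{f_1},\zeta_{f_2},\dots]$. For $p=2$ it is $\Sym\A(E)$, and $\zeta_f$ is the cup square of $f$.

The cohomology of an algebraic group carries natural Steenrod operations; see~\cite{Ep,Ma} and~\cite[\S1]{SFB2}. They are additive and satisfy the Cartan formula and the instability conditions, but $P^0$ (or $\mathrm{Sq}^0$) is a semilinear ring endomorphism rather than the identity. It sends $f\in\A(U)$ to $Ff$, and $\zeta_f$ to $\zeta_{Ff}$. For odd $p$ we have $\beta P^0(\zeta_f)=0$ and $\beta P^0(f)=\varepsilon\zeta_f$, where $\varepsilon\in\mathbb F_p^\times$ is a constant.

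\begin{lem}\label{lem:serre}
Let $U$ be unipotent and not elementary. Let $\varphi\in\A(U)^*$, and assume that every homogeneous polynomial relation among the classes $\zeta_f\in H^2(U,K)$ is also satisfied by the scalars $\varphi(f)^p$. Then there is a nonzero $g\in\A(U)$ such that $\varphi(F^jg)=0$ for all $j\ge0$.
\end{lem}

\begin{proof}
Let $\Phi$ be the intersection of the kernels of all additive characters. Then $E=U/\Phi$ is elementary, $\Phi\ne1$, and $\A(E)=\A(U)$. By the five-term exact sequence, $H^1(\Phi,K)^E$ embeds in the kernel of $H^2(E,K)\to H^2(U,K)$. This space of invariants is nonzero, since $\Phi$ and $E$ are unipotent. Choose a nonzero element of the kernel, and put its alternating part in symplectic form:
\[
c=\sum_{i=1}^qf_ig_i+\zeta_{g_0},\qquad f_1,g_1,\dots,f_q,g_q\text{ linearly independent}.
\]
If $q=0$, then $g_0\ne0$, and $\zeta_{F^jg_0}=0$ in $H^2(U,K)$ for all $j$. So $g=g_0$ works.

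Let $q>0$. We claim that the following classes vanish in $H^\bullet(U,K)$ for all $d\ge1$:
\[
s_d=\sum_i\bigl(\zeta_{f_i}^{p^d}\,\zeta_{F^dg_i}-\zeta_{g_i}^{p^d}\,\zeta_{F^df_i}\bigr).
\]
Put $b_d=\sum_i\bigl(\zeta_{f_i}^{p^{d-1}}\cdot F^dg_i-\zeta_{g_i}^{p^{d-1}}\cdot F^df_i\bigr)$. For odd $p$, the Cartan formula gives
\[
\beta P^0c=\varepsilon b_1,\qquad P^{p^{d-1}}b_d=b_{d+1},\qquad\beta P^{p^{d-1}}b_d=\varepsilon s_d.
\]
For $p=2$ it gives $\mathrm{Sq}^1c=b_1$ and $\mathrm{Sq}^{2^d}b_d=b_{d+1}$, and we have $s_d=b_d^2$. The claim follows.

Let $W$ be the span of $f_1,g_1,\dots,f_q,g_q$, and let $\omega=\sum f_i\wedge g_i$, a symplectic form on $W^*$. Define $v_j\in W^*$ by $v_j(f)=\varphi(F^jf)^{1/p^j}$. Evaluating the relation $(P^0)^js_d=0$ at the scalars $\varphi(f)^p$, we obtain
\[
\omega(v_j,v_{j+d})^{p^{j+d+1}}=0.
\]
So the $v_j$ span an isotropic subspace of $W^*$. This subspace is proper, so it annihilates some nonzero $g\in W$.
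\end{proof}

\subsection{Induction on subgroups}

\begin{prop}\label{prop:unipotent}
Let $U$ be unipotent, and let $f:K\to L$ be a morphism in $\Db\Rep(U)$ whose restriction to every elementary subgroup is nilpotent. Then $f$ is nilpotent.
\end{prop}

\begin{proof}
By noetherian induction, we may assume that $U$ is not elementary and that the restriction of $f$ to each proper closed subgroup is nilpotent. Let $\cI$ be the ideal of objects on which $f$ is nilpotent, and suppose that $K\notin\cI$. For $M\in\Db\Rep(U)$, put
\[
\sH(M)=\varinjlim_n\Ext^\bullet_U(M,M\otimes L^{\otimes n}),
\]
with transition maps given by $f$. This space has countable dimension, and it vanishes if and only if $M\in\cI$. If $M\otimes C(g)\in\cI$, then $\zeta_g$ is invertible on $\sH(M)$.

\emph{Step 1.} Let $M\notin\cI$, and let $g,g'\in\A(U)$ be independent. Then $M\otimes C(g'')\notin\cI$ for some nonzero $g''\in Kg+Kg'$. For otherwise $\zeta_g$ and all $\zeta_{g'}-c\zeta_g$ are invertible on $\sH(M)$, and $\zeta_g^{-1}\zeta_{g'}$ contradicts Lemma~\ref{lem:dixmier}.

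\emph{Step 2.} There is a finite or infinite sequence $h_1,h_2,\dots$, spanning a subspace $\A'\subset\A(U)$ of codimension at most $1$, such that
\[
M_m:=C(h_1)\otimes\dots\otimes C(h_m)\notin\cI\quad\text{for all }m.
\]
To construct it, fix a basis $f_1,f_2,\dots$ of $\A(U)$. Suppose that the terms chosen so far span a subspace of codimension at most $1$ in the span of $f_1,\dots,f_i$. If its codimension in the span of $f_1,\dots,f_{i+1}$ is $2$, apply Step~1 to a basis of a complement to obtain the next term. If the sequence is finite, ``$m$ large'' will refer to its last term.

The square of $\zeta_{h_i}$ acts by zero on $C(h_i)$. So for $g\in\A'$ and $m$ large, $\zeta_g$ acts nilpotently on $M_m$, and hence $M_m\in\la M_m\otimes C(g)\ra$. It follows that for any $g_1,\dots,g_s\in\A'$,
\begin{equation}\label{eqn:alive}
C(g_1)\otimes\dots\otimes C(g_s)\notin\cI.
\end{equation}

\emph{Step 3.} We can arrange that $\A'$ contains all $F^jg$ for some $g\ne0$. This is clear if $\A'=\A(U)$, since $U\ne1$. Otherwise write $\A'=\ker\varphi$, and choose $h_0$ with $\varphi(h_0)=1$. If $M_m\otimes C(h_0)\notin\cI$ for all $m$, we adjoin $h_0$ to the sequence and are in the previous case. If not, $\zeta_{h_0}$ is invertible on $\sH(M_m)\ne0$ for $m$ large. For any $g$, the class $\zeta_g-\varphi(g)^p\zeta_{h_0}$ acts nilpotently on this space for $m$ large. So $\varphi$ satisfies the hypothesis of Lemma~\ref{lem:serre}, and that lemma provides $g$.

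\emph{Step 4.} For this $g$, the subgroup $\ker g$ is proper. By Lemma~\ref{lem:QV} and~\eqref{eqn:cones}, we have $\bigotimes_{j<s}C(F^jg)\in\cI$ for some $s$. This contradicts~\eqref{eqn:alive}.
\end{proof}

\section{The detection theorem}\label{sec:detection}

\subsection{Nilpotence in general}\label{ss:nilpotence}

Let $X\subset\mathbb P(W)$ be a $G$-scheme, and let $\widehat X\subset W\smallsetminus\{0\}$ be the cone over it. Then $\widehat X$ is quasi-affine, and $\Perf^G(X)\cong\Perf^{G\times\Gm}(\widehat X)$. This equivalence identifies stabilizers and fibres. The preimage in $\V(\widehat X/(G\times\Gm))$ of an admissible set is admissible. In the proofs of our theorems we may therefore assume that $X$ is quasi-affine.

\begin{thm}\label{thm:nilpotence}
Let $G$ be an algebraic group over $K$, let $X$ be a $G$-scheme, and let $f:\cO_X\to L$ be a morphism in $\Perf^G(X)$. Suppose that for every $x\in X(K)$ and every elementary subgroup $E\subset G_x$, the morphism $f_x$ is nilpotent in $\Db\Rep(E)$. Then $f$ is nilpotent.
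\end{thm}

\begin{proof}
Assume that $X$ is quasi-affine and that $f$ is not nilpotent. By Chevalley's theorem, $G\subset\GL_n$ is the stabilizer of a line in some representation. So $G$ embeds in $H=\GL_n\times\Gm$ as the stabilizer of a vector, and $H/G$ is quasi-affine. Then $Y=H\times^GX$ is quasi-affine too, and $\Perf^G(X)\cong\Perf^H(Y)$.

Let $U$ be the unipotent radical of a Borel subgroup of $H$. By Kempf's vanishing theorem~\cite[II.4.5]{J}, $K$ is a direct summand of $R\Ind_U^HK$. Restriction from $H$ to $U$ is therefore injective on cohomology, and $f$ is not nilpotent in $\Perf^U(Y)$. This means that the functor
\[
\sH(N)=\varinjlim_nH^\bullet\bigl(U,R\Gamma(Y,L^{\otimes n}\otimes N)\bigr)
\]
does not vanish on $\cO_Y$. By Lemma~\ref{lem:orbit}, it does not vanish on some sheaf $N$ on an orbit $U/U_y$. For this sheaf,
\[
\sH(N)=\varinjlim_nH^\bullet(U_y,L_y^{\otimes n}\otimes N_y).
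\]
So $f_y$ is not nilpotent over $U_y$. By Proposition~\ref{prop:unipotent}, it is not nilpotent over some elementary subgroup of $U_y$. Since $y$ is $H(K)$-conjugate to a point $x\in X(K)$, and $H_x=G_x$, this contradicts the hypothesis.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:detection}}\label{ss:detection}

If $M\in\la N\ra$, then $\supp(M)\subset\supp(N)$ by Corollary~\ref{cor:tensor}.

For the converse, we translate the problem into one about nilpotence, as in~\cite{Ba2}. Complete the evaluation map to a triangle $N\otimes N^*\to\cO_X\xrightarrow{\eta}C$. Let $f:\cO_X\to C\otimes M\otimes M^*$ be the tensor product of $\eta$ with the coevaluation of $M$. We claim that
\begin{equation}\label{eqn:criterion}
M\in\la N\ra\quad\Longleftrightarrow\quad f\text{ is nilpotent}.
\end{equation}
Indeed, $\eta\otimes N=0$, so $\eta$ is nilpotent on each object of $\la N\ra$. Conversely, if $f^{\otimes n}=0$, then $\eta^{\otimes n}\otimes M^{\otimes n}=0$. The cone of $\eta^{\otimes n}$ lies in $\la N\ra$, so $M^{\otimes n}\in\la N\ra$. As $M$ is a summand of $M\otimes M^*\otimes M$, we get $M\in\la N\ra$.

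Now let $\supp(M)\subset\supp(N)$. For $x\in X(K)$ and an elementary subgroup $E\subset G_x$, Proposition~\ref{prop:elementary}\eqref{it:thick} gives $M_x\in\la N_x\ra$ in $\Db\Rep(E)$. By~\eqref{eqn:criterion} for $E$, the morphism $f_x$ is nilpotent over $E$. By Theorem~\ref{thm:nilpotence}, $f$ is nilpotent after extension of scalars to $K$. It is then nilpotent over $\bk$, and $M\in\la N\ra$. \qed

\medskip
The same proof applies when $G$, $X$, $M$ and $N$ are defined over $K$.

\part{Realization theorems}\label{pt:realization}

\textbf{Overview.} We compute the supports of Steinberg modules in Section~\ref{sec:steinberg}. From them we obtain all admissible sets in Section~\ref{sec:realization}, which completes the classification. Section~\ref{sec:reductive} returns to reductive groups.

\section{Supports of Steinberg modules}\label{sec:steinberg}

In this section $G=\GL_n$. Let $\Fr$ be the endomorphism which raises matrix entries to the $p$-th power. On coordinates it acts by
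\[
\Fr(e_0,e_1,e_2,\dots)=(e_1^{(p)},e_2^{(p)},\dots),
\]
where $e^{(p)}$ is the entrywise $p$-th power. Let $\St_r$ be the simple module of highest weight $(p^r-1)(n-1,\dots,1,0)$. It is simple and projective over $G_r=\ker\Fr^r$; see~\cite[II.10.2]{J}. Let $\V_{\ge r}\subset\V(G)$ be the subset defined by $e_0=\dots=e_{r-1}=0$.

\begin{lem}\label{lem:projective}
If $M\in\Rep(G)$ is projective over $G_r$, then $\supp(M)\subset\V_{\ge r}$.
\end{lem}

\begin{proof}
Suppose that some $\gamma\in\supp(M)$ has first nonzero coordinate $e_i$ with $i<r$. By Lemma~\ref{lem:admissible}, we may assume that $e_j=0$ for $j\ge s$, for some $s>i$. Since $(p-1)\sum_{i<j<s}p^{i-j}<1$, there are positive integers $w_i,\dots,w_{s-1}$, with $w_i$ divisible by $p^s$, such that
\[
w_j>p^{i-j}w_i\quad(j>i),\qquad(p-1)\sum_{j>i}w_j<w_i.
\]
Give $e_j$ the weight $w_j$. Filter $W=K^n$ by letting $W^{m}$ be the sum of the images of the monomials in the $e_j$ of weight at least $m$. Since $e_j^p=0$, a nonzero monomial of weight greater than $w_i$ is a proper multiple of $e_i$. Hence $W^{w_i+1}\subset\sum_je_je_iW$, and Nakayama's lemma gives $e_iW\not\subset W^{w_i+1}$. So $e_i$ induces a nonzero operator $e$ of degree $w_i$ on the associated graded space.

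Split the filtration by a cocharacter $\nu$. Conjugate $\gamma$ by $\nu(z)$, and rescale it by $z^{-p^iw_i}$. As $z\to0$, the $i$-th coordinate tends to $e$. For $j>i$, the $j$-th coordinate is divisible by $z^{w_j-p^{i-j}w_i}$, so it tends to $0$. Since $\supp(M)$ is admissible, it contains the limit $\mu$. Now $\mu$ is a nontrivial element of $\V(G_r)$, and $M$ is injective over $E_\mu\subset G_r$. This contradicts Proposition~\ref{prop:elementary}\eqref{it:injective}.
\end{proof}

\begin{prop}\label{prop:steinberg}
We have $\supp(\St_r)=\V_{\ge r}$.
\end{prop}

\begin{proof}
The map $\Fr^r:\V_{\ge r}\to\V(G)$ is bijective. By Lemma~\ref{lem:projective}, it suffices to show that $S=\Fr^r(\supp\St_r)$ contains every $\gamma\in\V(G)$. The set $S$ contains $1$, is stable under $K^\times$, and is defined by finitely many polynomial equations.

Let $E=E_\gamma$. Each coordinate $e_j$ on $\V(E)=\A(E)^*$ is a polynomial in $p$-power roots of finitely many of the functions $\varphi\mapsto\varphi(f_i)$. So $S\cap\V(E)$ is the preimage of a closed cone in some $K^m$. By (R3) it is the support of some $N\in\Db\Rep(E)$.

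Let $H\subset G_K$ be the scheme-theoretic preimage of $E$ under $\Fr^r$, and regard $N$ as a complex of $H$-modules. In $\V(H)$ we have $\supp(\St_r)\subset\supp(N)$. By the detection theorem over $K$, we get $\St_r\in\la N\ra$ in $\Db\Rep(H)$. The functor
\[
\Psi=\Hom_{G_r}(\St_r,-):\Rep(H)\to\Rep(E)
\]
is exact, and $\Psi(N\otimes L)\cong N\otimes\Psi(L)$. Therefore $K=\Psi(\St_r)$ lies in $\la N\ra$ in $\Db\Rep(E)$. So $\supp(N)=\V(E)$, and $\gamma\in S$.
\end{proof}

\section{The realization theorem}\label{sec:realization}

\subsection{A vector bundle on the commuting scheme}

Let $D_r\subset\gl_n^r$ be the scheme of commuting tuples $(y_0,\dots,y_{r-1})$ with $y_j^p=0$. We view $D_r(K)$ as a subset of $\V(\GL_n)$ by appending zeros. Let $\Gm$ act on $y_j$ with weight $p^{r-1-j}$; its orbits are those of the action of $K^\times$.

The operators $\Theta_\mu$, for $\mu\in D_r$, form a $\GL_n$-equivariant homogeneous endomorphism of $\St_r\otimes\cO_{D_r}$ whose $p$-th power is zero. This is the universal operator of~\cite{FP2}. By Lemma~\ref{lem:projective}, $\St_r\otimes\cO$ has free fibres over $\cO[\Theta]/(\Theta^p)$ away from $0$, so it is locally free over this ring. Hence the cokernel of $\Theta$ is a $\GL_n\times\Gm$-equivariant vector bundle $\cC$ on $D_r\smallsetminus\{0\}$. Its fibre $\cC_\mu=\St_r/\Theta_\mu\St_r$ is a module for the centralizer of $\mu$.

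\begin{lem}\label{lem:fibre}
Let $\mu\in D_r(K)$ be nonzero, and let $\gamma\in\V(\GL_n)$ have coordinates $e_j$ that commute with those of $\mu$. Then $\gamma\in\supp(\cC_\mu)$ if and only if $(e_0,\dots,e_{r-1})=c\cdot\mu$ for some $c\in K$.
\end{lem}

\begin{proof}
Let $E=1+\fm$ be the elementary group attached to $\gamma$ and $\mu$ in the proof of Lemma~\ref{lem:envelope}. By Lemma~\ref{lem:join} and Proposition~\ref{prop:steinberg}, $\gamma\in\supp(\cC_\mu)$ if and only if $\gamma=(c\cdot\mu)\,\delta$ for some $c\in K$ and $\delta\in\V(E)\cap\V_{\ge r}$. The first $r$ coordinates of such a product are those of $c\cdot\mu$, and the remaining ones are those of $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:realization}}

By Lemma~\ref{lem:admissible}, we need only realize a given admissible set $S$. As in~\S\ref{ss:nilpotence}, we may assume that $X$ is locally closed in a finite-dimensional $G$-module $\bA$. Fix an embedding $G\subset\GL_n$.

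Choose $r\ge1$ such that $S$ is the preimage of a closed set under $\tau_r$. Let $Z\subset\bA\times D_r$ be the $\bk$-closure of $\tau_r(S)$, so that $S=\tau_r^{-1}(Z)$. Give $Z$ a $G\times\Gm$-stable scheme structure, by taking the scheme-theoretic image of $G\times\Gm\times Z_{\mathrm{red}}$. Since supports are compatible with restriction to $X$, we may now assume that $X=\bA$.

Put $Z_0=Z\cap(\bA\times\{0\})$ and $Z^\circ=Z\smallsetminus Z_0$. Let $\cF$ be the pullback of $\cC\otimes\cC^*$ to $Z^\circ$. Consider the following complexes of equivariant $\cO(\bA)$-modules:
\[
\cA=R\Gamma(Z^\circ,\cF)^{\Gm},\qquad\cB=\cO(Z_0)\otimes\St_r.
\]
The first is the cohomology of a coherent sheaf on $\operatorname{Proj}\cO(Z)$, which is projective over $\bA$. Since $\bA$ is smooth, both belong to $\Perf^G(\bA)$. We will show that $\supp(\cA\oplus\cB)=S$.

Fix $(x,\gamma)\in\V(\bA/G)$. Write $\tau_r(x,\gamma)=(x,\bar\gamma)$ and $E=E_\gamma$.

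\emph{The support of $\cB$.} The derived fibre of $\cO(Z_0)$ at $x$ vanishes if $x\notin Z_0$. If $x\in Z_0$, it contains the trivial module as a summand, split off by the maps $\cO(\bA)\to\cO(Z_0)\to K$. By Proposition~\ref{prop:steinberg} and Corollary~\ref{cor:tensor}, $\supp(\cB)$ is the part of $S$ where $\bar\gamma=0$.

\emph{The support of $\cA$ is contained in $S$.} Let $Z^\circ_x$ be the fibre of $Z^\circ$ over $x$, a quasi-affine $E$-scheme. Computing $\cA_x$ with the Koszul resolution of the point $x$, we see that it is a summand of a finite iterated extension of shifts of the complexes
\[
R\Gamma(Z^\circ_x,\cF\otimes N_i),\qquad N_i=\mathrm{Tor}_i^{\cO(\bA)}(\cO_{Z^\circ},K).
\]
Suppose that $\gamma\in\supp(\cA_x)$. By Lemma~\ref{lem:fixed}, $E$ fixes a point $\mu\in Z^\circ_x(K)$ such that $\gamma\in\supp(\cF_\mu)\subset\supp(\cC_\mu)$. The coordinates of $\gamma$ then commute with those of $\mu$, and Lemma~\ref{lem:fibre} gives $\bar\gamma=c\cdot\mu$. As $Z$ is closed and $\Gm$-stable, $(x,\bar\gamma)\in Z$.

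\emph{The support of $\cA$ contains the rest of $S$.} Suppose that $\mu=\bar\gamma$ is nonzero and that $(x,\mu)\in Z$. Then $E$ fixes $(x,\mu)$, and $\gamma\in\supp(\cC_\mu)$ by Lemma~\ref{lem:fibre}. The identity section of $\cF$ and evaluation at $(x,\mu)$ give morphisms
\[
K\to\cA_x\to\End(\cC_\mu)
\]
in $\Db\Rep(E)$, whose composition is the unit of the algebra $\End(\cC_\mu)$. So $\cC_\mu$ is a summand of $\cA_x\otimes\cC_\mu$, and $\gamma\in\supp(\cA_x)$. \qed

\subsection{Proof of Theorem~\ref{thm:classification}}

Recall that $\V(X/G)$ is the set of $K$-points of a closed subscheme of $X\times\prod_j\gl_n$. The residue fields of this scheme are countably generated over $\bk$, so each of its points is the image of a $K$-point. The scheme is compact in the constructible topology, and admissible sets come from subsets that are open and closed in this topology.

Let $\cI$ be a thick tensor ideal, and suppose that $\supp(M)\subset\bigcup_{N\in\cI}\supp(N)$. By compactness, finitely many $N$ suffice. Applying Theorem~\ref{thm:detection} to their direct sum gives $M\in\cI$. So $\cI$ is determined by its support. By Theorem~\ref{thm:realization}, the supports of ideals are exactly the unions of admissible sets.

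Each $\cP_v$ is prime by Corollary~\ref{cor:tensor}. Conversely, let $\cP$ be prime. The sets $\supp(M)\smallsetminus\supp(N)$, with $M\notin\cP$ and $N\in\cP$, are nonempty by Theorem~\ref{thm:detection}. By Corollary~\ref{cor:tensor}, this family is closed under finite intersections. By compactness the sets have a common point $v$, and then $\cP=\cP_v$.

Finally, by Theorem~\ref{thm:realization}, $\cP_v=\cP_{v'}$ if and only if $v$ and $v'$ lie in the same admissible sets. The intersection of the admissible sets containing $v$ is the closure of its orbit $O$, because this closure equals $\bigcap_r\tau_r^{-1}\bigl(\overline{\tau_r(O)}\bigr)$. \qed

\section{Applications to reductive groups}\label{sec:reductive}

\subsection{Commuting nilpotent elements}

Let $G$ be as in~\S\ref{ss:main}, with $p>h$. Let $U$ be the unipotent radical of a Borel subgroup $B$, let $\fu$ be its Lie algebra, and let $\cN$ be the nilpotent cone. All elements of $\cN$ are $p$-nilpotent. We use two known facts.
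\begin{itemize}
\item There is a $G$-equivariant isomorphism $\exp$ from $\cN$ to the unipotent variety. It identifies $\fu$, equipped with the Campbell--Hausdorff group law, with $U$; see~\cite[Part~II]{Se3}.
\item Any set of commuting nilpotent elements is conjugate to a subset of $\fu$; see~\cite{LMT}.
\end{itemize}

\begin{prop}\label{prop:exp}
The map $(e_j)\mapsto\exp\bigl(\sum_je_jt^{1/p^j}\bigr)$ is a $G(K)\times K^\times$-equivariant bijection from the set~\eqref{eqn:V-intro} to $\V(G)$. It matches the two notions of admissible subset.
\end{prop}

\begin{proof}
Let $\gamma\in\V(G)$. The trivial module is a summand of $R\Gamma(G/U,\cO)$, and $G/U$ is quasi-affine. By Lemma~\ref{lem:fixed}, $E_\gamma$ has a fixed point on $G/U$. So $\gamma$ is conjugate to an element of $\V(U)$.

Write an element of $U(R)$ as $\exp\xi$, with $\xi\in\fu\otimes R$. Since $\fu$ is nilpotent of class less than $p$, the elements $\exp\xi(t)$ and $\exp\xi(s)$ commute if and only if $[\xi(t),\xi(s)]=0$. In that case their product is $\exp(\xi(t)+\xi(s))$. Hence $\exp\xi\in\V(U)$ if and only if $\xi$ is an additive series with commuting coefficients. This proves bijectivity. By~\eqref{eqn:finite}, each coordinate on either side is a polynomial in finitely many coordinates on the other.
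\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reductive}]
Part~(1) follows from Theorem~\ref{thm:classification}, together with Lemma~\ref{lem:GLn} or Proposition~\ref{prop:exp}.

The sequences with $e_j=0$ for $j\ge r$ correspond to the homomorphisms from the $r$-th Frobenius kernel of $\Ga$ to $G$, with $t^{1/p^{r-1}}$ as the parameter. By~\cite[\S6]{SFB2}, $\supp(M)$ meets this set in $V_{G_r}(M)(K)$. Replacing all $e_j$ with $j\ge r$ by zero preserves the set~\eqref{eqn:V-intro}. For $r$ large, it does not affect membership in $\supp(M)$ or $\supp(N)$. So part~(2) follows from Theorem~\ref{thm:detection}.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:classification} also applies to the geometric side of~\cite{AR}. For the Springer resolution $\widetilde\cN$, we have $\Db\Coh^{G\times\Gm}(\widetilde\cN)\cong\Perf^{B\times\Gm}(\fu)$. The set $\V(\fu/(B\times\Gm))$ consists of the commuting sequences $(x,e_0,e_1,\dots)$ in $\fu$. It is therefore a copy of $\V(B)$, in which the point of the Springer resolution has taken the place of the first coordinate.
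\end{rmk}

\subsection{Tilting modules}

Let $G$ be any connected reductive group, and let $p$ be arbitrary. For a dominant weight $\lambda$, let $\tilt(\lambda)$ be the indecomposable tilting module of highest weight $\lambda$. The category $\Db\Rep(G)$ is equivalent to the bounded homotopy category of tilting modules, and each object has a unique minimal complex there.

\begin{cor}\label{cor:cells}
Let $M\in\Db\Rep(G)$, and let $T$ be a tilting module. Then $\supp(M)\subset\supp(T)$ if and only if every term of the minimal tilting complex of $M$ is a summand of $T\otimes T'$ for some tilting module $T'$.

In particular, $\lambda$ and $\mu$ lie in the same weight cell if and only if $\supp\tilt(\lambda)=\supp\tilt(\mu)$. Under the assumptions of Theorem~\ref{thm:reductive}, this holds if and only if $V_{G_r}(\tilt(\lambda))=V_{G_r}(\tilt(\mu))$ for all $r$.
\end{cor}

\begin{proof}
Tilting modules are stable under tensor products. So the objects whose minimal complex has the stated form make up a thick tensor ideal, and this ideal is $\la T\ra$. Now apply Theorem~\ref{thm:detection} and Theorem~\ref{thm:reductive}(2).
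\end{proof}

\begin{cor}
A finite-dimensional $\GL_n$-module is projective over the $r$-th Frobenius kernel if and only if it is isomorphic, in the derived category, to a bounded complex of summands of modules $\St_r\otimes T'$ with $T'$ tilting.
\end{cor}

\begin{proof}
The module $\St_r$ is tilting. So the condition is necessary by Lemma~\ref{lem:projective}, Proposition~\ref{prop:steinberg} and Corollary~\ref{cor:cells}. It is sufficient because a module of finite projective dimension over a finite group scheme is projective.
\end{proof}

\begin{thebibliography}{AHR2}

\bibitem[AH]{AH} P.~Achar and W.~Hardesty, \emph{Silting complexes of coherent sheaves and the Humphreys conjecture}, arXiv:2106.04268.

\bibitem[AHR1]{AHR1} P.~Achar, W.~Hardesty, and S.~Riche, \emph{On the Humphreys conjecture on support varieties of tilting modules}, Transform. Groups \textbf{24} (2019).

\bibitem[AHR2]{AHR2} P.~Achar, W.~Hardesty, and S.~Riche, \emph{Conjectures on tilting modules and antispherical $p$-cells}, arXiv:1812.09960.

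\bibitem[AR]{AR} P.~Achar and S.~Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. \textbf{214} (2018).

\bibitem[AS]{AS} G.~Avrunin and L.~Scott, \emph{Quillen stratification for modules}, Invent. Math. \textbf{66} (1982).

\bibitem[Ba1]{Ba1} P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. \textbf{588} (2005).

\bibitem[Ba2]{Ba2} P.~Balmer, \emph{On the surjectivity of the map of spectra associated to a tensor-triangulated functor}, Bull. Lond. Math. Soc. \textbf{50} (2018).

\bibitem[Be]{Be} C.~Bendel, \emph{Cohomology and projectivity of modules for finite group schemes}, Math. Proc. Cambridge Philos. Soc. \textbf{131} (2001).

\bibitem[BCR]{BCR} D.~Benson, J.~Carlson, and J.~Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. \textbf{153} (1997).

\bibitem[BIKP]{BIKP} D.~Benson, S.~Iyengar, H.~Krause, and J.~Pevtsova, \emph{Stratification for module categories of finite group schemes}, J. Amer. Math. Soc. \textbf{31} (2018).

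\bibitem[Bez]{Bez} R.~Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. \textbf{166} (2006).

\bibitem[BKN]{BKN} B.~Boe, J.~Kujawa, and D.~Nakano, \emph{Tensor triangular geometry for quantum groups}, arXiv:1702.01289.

\bibitem[Ca1]{Ca1} J.~Carlson, \emph{The varieties and the cohomology ring of a module}, J. Algebra \textbf{85} (1983).

\bibitem[Ca2]{Ca2} J.~Carlson, \emph{The variety of an indecomposable module is connected}, Invent. Math. \textbf{77} (1984).

\bibitem[CI]{CI} J.~Carlson and S.~Iyengar, \emph{Thick subcategories of the bounded derived category of a finite group}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[Co]{Co} K.~Coulembier, \emph{On naturality of cohomological support for small quantum groups}, arXiv:2611.10519.

\bibitem[DG]{DG} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques}, Masson, 1970.

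\bibitem[Ep]{Ep} D.~B.~A.~Epstein, \emph{Steenrod operations in homological algebra}, Invent. Math. \textbf{1} (1966).

\bibitem[F1]{F1} E.~Friedlander, \emph{Support varieties for rational representations}, Compos. Math. \textbf{151} (2015).

\bibitem[F2]{F2} E.~Friedlander, \emph{Support varieties and stable categories for algebraic groups}, Compos. Math. \textbf{159} (2023).

\bibitem[FP1]{FP1} E.~Friedlander and J.~Pevtsova, \emph{$\Pi$-supports for modules for finite group schemes}, Duke Math. J. \textbf{139} (2007).

\bibitem[FP2]{FP2} E.~Friedlander and J.~Pevtsova, \emph{Constructions for infinitesimal group schemes}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem[Ha]{Ha} J.~Hall, \emph{The Balmer spectrum of a tame stack}, Ann. K-Theory \textbf{1} (2016).

\bibitem[J]{J} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[La]{La} E.~Lau, \emph{The Balmer spectrum of certain Deligne--Mumford stacks}, Compos. Math. \textbf{159} (2023).

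\bibitem[LMT]{LMT} P.~Levy, G.~McNinch, and D.~Testerman, \emph{Nilpotent subalgebras of semisimple Lie algebras}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009).

\bibitem[Ma]{Ma} J.~P.~May, \emph{A general algebraic approach to Steenrod operations}, in Lecture Notes in Math. \textbf{168}, Springer, 1970.

\bibitem[Os]{Os} V.~Ostrik, \emph{Tensor ideals in the category of tilting modules}, Transform. Groups \textbf{2} (1997).

\bibitem[QV]{QV} D.~Quillen and B.~Venkov, \emph{Cohomology of finite groups and elementary abelian subgroups}, Topology \textbf{11} (1972).

\bibitem[Se1]{Se1} J.-P.~Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology \textbf{3} (1965).

\bibitem[Se2]{Se2} J.-P.~Serre, \emph{Groupes alg\'ebriques et corps de classes}, Hermann, 1959.

\bibitem[Se3]{Se3} J.-P.~Serre, \emph{Moursund Lectures 1998}, arXiv:math/0305257.

\bibitem[Su]{Su} A.~Suslin, \emph{Detection theorem for finite group schemes}, J. Pure Appl. Algebra \textbf{206} (2006).

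\bibitem[SFB1]{SFB1} A.~Suslin, E.~Friedlander, and C.~Bendel, \emph{Infinitesimal $1$-parameter subgroups and cohomology}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem[SFB2]{SFB2} A.~Suslin, E.~Friedlander, and C.~Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem[Th]{Th} R.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997).

\end{thebibliography}

\end{document}
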